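# The Kramers turnover in several dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Langevin dynamics with friction $\gamma$ in a double-well potential on $\mathbb R^d$, $d\ge2$, at low temperature $\varepsilon$. A vanishing noise, which turns the velocity and conserves the energy, replaces the ergodic hypothesis of reaction-rate theory. We compute the spectral gap up to a factor $1+o(1)$, however $\gamma$ depends on $\varepsilon$. The Eyring–Kramers formula survives as long as $\gamma\gg\varepsilon^d$. At $\gamma\asymp\varepsilon^d$ it is multiplied by a universal function, and for smaller friction it gives way to an energy-diffusion law. This establishes the turnover predicted by RRKM theory. The required strength of the conservative noise is optimal for $d\ge3$, and optimal up to logarithms for $d=2$. The proof rests on a reduction of the gap to a capacity, uniform in the friction, and on a local equilibration estimate that holds on vanishingly small parts of an energy shell.

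## 1. Introduction

Consider a particle in a double-well potential $U$ on $\mathbb R^d$, coupled with friction $\gamma>0$ to a heat bath at temperature $\varepsilon$. Its state $z_t=(q_t,p_t)$ solves $dq=p\,dt$ and
$$
dp=-\nabla U(q)\,dt-\gamma p\,dt+\sqrt{2\gamma\varepsilon}\,dB+\sqrt{2\sigma}\sum_{i<k}(p_ie_k-p_ke_i)\circ dW^{ik}, \tag{1.1}
$$
with independent Brownian motions $B$ and $W^{ik}$. For $\sigma=0$ this is Kramers' equation [14]. The last term turns the velocity without changing the energy $H=|p|^2/2+U(q)$. Its strength $\sigma$ will tend to zero with $\varepsilon$. We ask how the rate of transitions between the wells depends on $\gamma$.

In the overdamped limit the answer is the Eyring–Kramers formula. It was proved by potential theory [5], by semiclassical analysis [10], and by Menz and Schlichting [19] through a decomposition of the landscape. For fixed $\gamma$ and $\sigma=0$, sharp asymptotics are due to Hérau, Hitrik and Sjöstrand [12]; see also Bony, Le Peutrec and Michel [3]. Lee, Ramil and Seo [16] obtained the mean transition time. None of these results allows $\gamma$ to vanish with $\varepsilon$.

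Kramers already saw that the formula must fail at weak friction, because a particle without friction cannot gain the energy needed to cross. The passage between the two regimes is called the *turnover*. For $d=1$, Mel'nikov and Meshkov [18] derived it formally at the scale $\gamma\asymp\varepsilon$.

In several dimensions a new mechanism appears. A particle with excess energy of order $\varepsilon$ still has to find a neck of width $\sqrt\varepsilon$. The Rice–Ramsperger–Kassel–Marcus (RRKM) theory [17] postulates that the particle is equidistributed on its energy shell, so that the search takes a time $\varepsilon^{1-d}$. The energy changes by $\varepsilon$ in a time $\varepsilon/\gamma$, and the two times agree when $\gamma\asymp\varepsilon^d$. The resulting weak-friction law is that of Borkovec and Berne [4]. Energy diffusion with a loss term above the barrier is a standard heuristic model for the crossover [6, 9]. We know of no earlier rigorous asymptotics at this scale.

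The postulate is false for some potentials, for instance separable ones. As Olla, Varadhan and Yau [21] did for the Euler equations, we replace it by a weak conservative noise. We then prove, for every nondegenerate double well and uniformly over all $\gamma>0$, that the spectral gap is
$$
\lambda=(1+o(1))\;\lambda_{\rm TST}\;K(\gamma)\;R_d(\theta),\qquad \theta=\mathrm{const}\cdot\gamma/\varepsilon^{d}.
$$
Here $\lambda_{\rm TST}$ is the rate of transition state theory and $K$ is Kramers' transmission factor. The function $R_d$ depends only on the dimension, and $\sigma$ does not appear in the result.

The main difficulty is that the trajectories leaving the neck occupy only a fraction $\varepsilon^{d-1}$ of the energy shell. Equidistribution in $L^2$ says nothing about them. For $\sigma=0$ we obtain only two-sided bounds, which place the turnover between $\varepsilon^d$ and $\varepsilon$. Whether deterministic chaos alone can produce the formula remains open.

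Section 2 outlines the approach and states the results. Section 3 reduces the gap to a capacity, Section 4 proves local equilibration, and Section 5 computes the capacity. Two auxiliary facts are proved in the appendices.

### 1.1. Generator and spectral gap

The generator of (1.1) is $L=X+\gamma S+\sigma Q$, where
$$
X=p\cdot\nabla_q-\nabla U\cdot\nabla_p,\qquad S=\varepsilon\Delta_p-p\cdot\nabla_p,
$$
and $Q$ is the Laplacian of the sphere acting on $n=p/|p|$. We use the unnormalized invariant measure $\mu=e^{-H/\varepsilon}dq\,dp$, and write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and norm of $L^2(\mu)$. The adjoint $L^*=-X+\gamma S+\sigma Q$ is obtained from $L$ by reversing $p$. The Dirichlet form is
$$
\mathcal E(f)=-\langle Lf,f\rangle=\int\big(\gamma\varepsilon|\nabla_pf|^2+\sigma|\nabla_nf|^2\big)\,d\mu .
$$
The operator $L$ is hypoelliptic. The standard argument [11, Proposition 5.5], with cutoffs that are functions of $H$, shows that $C_c^\infty$ is a core for $L$ and $L^*$. Their domains contain all smooth functions whose derivatives up to order two grow at most polynomially.

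Let $P_t=e^{tL}$, and let $L^2_0$ be the space of functions of mean zero. The *spectral gap* $\lambda$ is the infimum of the real part of the spectrum of $-L$ on $L_0^2$.

### 1.2. Setting and assumptions

**Assumption 1.1 (Double well).** We have $d\ge2$. The potential $U$ is smooth with bounded Hessian, and $U(q)\ge c|q|$ and $|\nabla U(q)|\ge c$ for large $|q|$. It has exactly three critical points, all nondegenerate: two minima $m_1,m_2$ and a saddle at the origin. With $q=(q_1,q')$,
$$
U(q)=-\tfrac12\omega_1^2q_1^2+\tfrac12\sum_{i\ge2}\omega_i^2q_i^2+O(|q|^3).
$$

**Assumption 1.2 (Conservative noise).** Put $\Lambda=|\log\varepsilon|$ if $d=2$ and $\Lambda=1$ if $d\ge3$. Then
$$
\text{(N1)}\quad 0\le\sigma\le|\log\varepsilon|^{-4},\qquad\qquad \text{(N2)}\quad \sigma/(\varepsilon\Lambda^2)\to\infty .
$$

For example, $\sigma=\varepsilon^s$ is allowed for every $0<s<1$. Condition (N1) keeps the noise from affecting a single passage over the saddle.

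The set $\{U<0\}$ has two components $\Omega_j\ni m_j$, whose closures meet only at $0$. Near $0$ we take $\Omega_2$ to lie in $\{q_1>0\}$. The wells in phase space are $W_j=\{H<0,\ q\in\Omega_j\}$. Let $Z_j=\mu(W_j)$, let $V_j$ be the Lebesgue volume of $W_j$, and put
$$
Z_*=\frac{Z_1Z_2}{Z_1+Z_2},\qquad V_*=\frac{d\,V_1V_2}{V_1+V_2},\qquad \Phi=\frac{(2\pi)^{d-1}\varepsilon^d}{\omega_2\cdots\omega_d}.
$$
The number $\Phi$ is the one-way equilibrium flux over the saddle. By Laplace's method,
$$
\lambda_{\rm TST}:=\frac{\Phi}{Z_*}=(1+o(1))\sum_{j=1,2}\frac{\omega_1}{2\pi}\sqrt{\frac{\det\nabla^2U(m_j)}{|\det\nabla^2U(0)|}}\;e^{U(m_j)/\varepsilon}.
$$

All limits are taken along arbitrary sequences $(\varepsilon,\gamma,\sigma)$ with $\varepsilon\to0$. They are therefore uniform in $\gamma$, and we may pass to subsequences freely. Put $\beta=\min(\gamma,1/\gamma)$. A quantity is *tame* if it is $O(\varepsilon^{-C})$ for some $C$. It is *negligible*, written "negl", if it is $O(\beta\varepsilon^N)$ for every $N$. We often use that $\mu(H\ge-2\varepsilon)\le C$.

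## 2. Outline of the approach and main results

The overdamped dynamics has two time scales: relaxation in a well and transitions between wells. At weak friction, relaxation in a well splits further into mixing on an energy shell and diffusion of the energy. We therefore decompose the landscape into wells, as in [19], and then decompose each well into shells.

### 2.1. Partition of phase space and the capacity

Write $x=H/\varepsilon$. Fix a smooth decreasing function $\chi_0$ that equals $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$. Define
$$
\chi=\chi_0(x)\mathbf 1_{W_2},\qquad r=\beta e^{-1/\sqrt\varepsilon},\qquad h=r(r-L)^{-1}\chi,\qquad \nu=r\langle\chi,\chi-h\rangle .
$$
The function $h$ is smooth, takes values in $[0,1]$, and solves $Lh=r(h-\chi)$. It plays the role of the equilibrium potential, and $\nu$ that of the capacity. Similar devices are used in [2, 15].

**Theorem 2.1 (Reduction to the capacity).** *Let Assumption 1.1 hold and $0\le\sigma\le1$. For small $\varepsilon$, the gap $\lambda$ is a simple eigenvalue of $-L$ on $L_0^2$, and the remaining spectrum lies in $\{\operatorname{Re}\ge c\beta\}$. Uniformly in $t\ge0$,*
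$$
\|P_t\|_{L^2_0\to L^2_0}=(1+o(1))e^{-\lambda t}.
$$
*Moreover, $\|h-\chi\|$ is tame and $\nu=(1+o(1))Z_*\lambda+\mathrm{negl}$.*

### 2.2. Local equilibration

We use $(q,n,x)$ as coordinates, with $p=vn$ and $v=\sqrt{2(\varepsilon x-U(q))}$. Then $\mu=\varepsilon v^{d-2}e^{-x}dq\,dn\,dx$ and
$$
\mathcal E(f)=\int\Big(\gamma v^d|\partial_xf|^2+\varepsilon\big(\sigma+\gamma\varepsilon v^{-2}\big)v^{d-2}|\nabla_nf|^2\Big)e^{-x}\,dq\,dn\,dx. \tag{2.1}
$$

**Theorem 2.2 (Local equilibration).** *Let Assumptions 1.1 and 1.2 hold, and let $\delta=\gamma/\varepsilon$ be bounded. Along a subsequence there are continuous functions $h_1,h_2:\mathbb R\to[0,1]$ such that $g_1=h_1$ and $g_2=1-h_2$ satisfy*
$$
\int(g_j^2+g_j'^2)\,e^{-x}dx\le C\liminf\nu/\gamma<\infty. \tag{2.2}
$$
*For all compact sets $B\subset\Omega_j$ and $I\subset\mathbb R$, the following hold.*

1. *$h\to h_j(x)$ in $L^2(B\times S^{d-1}\times I,\,dq\,dn\,dx)$.*
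2. *$\int|h-h_j(x)|\,d\mathfrak m\to0$ for all measures $\mathfrak m$ carried by $\{q\in B,\ x\in I\}$ that satisfy, for a fixed $A$,*
$$
\mathfrak m\le A\mu/\Phi,\qquad \mathfrak m(x\in J)\le A\sqrt\delta\quad\text{for every interval $J$ of length }\sqrt\delta. \tag{2.3}
$$

Part 2 is the form of the RRKM postulate that we need. It allows $\mathfrak m$ to be concentrated on a fraction $\varepsilon^{d-1}$ of each shell.

### 2.3. Main results

Put $\varrho(x)=x_+^{d-1}e^{-x}/(d-1)!$ and define the *turnover function*
$$
R_d(\theta)=\inf\Big\{\theta\int\psi'^2e^{-x}dx+\int\psi^2\varrho\,dx:\ \psi\text{ bounded},\ 1-\psi\in H^1(\mathbb R,e^{-x}dx)\Big\}.
$$
It is continuous, with $R_d(\theta)\sim\theta$ as $\theta\to0$ and $R_d(\theta)\to1$ as $\theta\to\infty$ (Appendix A). Put also
$$
\theta=\frac{\gamma V_*}{\Phi},\qquad K(\gamma)=\sqrt{1+\frac{\gamma^2}{4\omega_1^2}}-\frac{\gamma}{2\omega_1}.
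$$

**Theorem 2.3 (Capacity estimate).** *Under Assumptions 1.1 and 1.2, $\nu=(1+o(1))\,\Phi K(\gamma)R_d(\theta)$.*

**Theorem 2.4 (Turnover formula).** *Under Assumptions 1.1 and 1.2, uniformly in $\gamma\in(0,\infty)$,*
$$
\lambda=(1+o(1))\,\lambda_{\rm TST}\,K(\gamma)\,R_d(\theta).
$$

*Proof.* Combine Theorems 2.1 and 2.3. The negligible term can be dropped because $\Phi K(\gamma)R_d(\theta)\ge c\beta\varepsilon^d$. ∎

**Corollary 2.5 (The three regimes).** *Under the same assumptions:*

1. *If $\gamma\ll\varepsilon^d$, then $\lambda\sim\gamma V_*/Z_*$.*
2. *If $\varepsilon^d\ll\gamma\ll1$, then $\lambda\sim\lambda_{\rm TST}$.*
3. *If $\gamma\ge c>0$, then $\lambda\sim K(\gamma)\lambda_{\rm TST}$.*

The first case is the Borkovec–Berne law. Its prefactor involves the phase-space volume of the whole wells, and not only Hessians at critical points. In the third case, letting $\gamma\to\infty$ recovers the overdamped formula of [19] for $\gamma\lambda$.

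### 2.4. Optimality of the assumption on the noise

**Proposition 2.6.** *Let Assumption 1.1 and (N1) hold, so that $\sigma=0$ is allowed, and let $\gamma\le1$. For small $\varepsilon$,*
$$
c\min(1,\gamma/\varepsilon)\le\lambda/\lambda_{\rm TST}\le C\min(1,\gamma/\varepsilon^d).
$$
*If $U(q)=U_1(q_1)+U_2(q')$, then also $\lambda/\lambda_{\rm TST}\le C(\gamma+\sigma)/\varepsilon$.*

For a separable potential with $\sigma\ll\varepsilon$ and $\varepsilon^d\ll\gamma\ll\varepsilon$, this gives $\lambda=o(\lambda_{\rm TST})$, so the turnover formula fails. Hence (N2) is optimal for $d\ge3$, and optimal up to the factor $|\log\varepsilon|^2$ for $d=2$. The proof is in Section 5.5.

## 3. Reduction to the capacity

### 3.1. Hypocoercivity

Let $\Pi$ be the Gaussian average over $p$, let $f^\perp=f-\Pi f$, and let $L_0=\varepsilon\Delta_q-\nabla U\cdot\nabla_q$. We use the local Poincaré inequality [19, Theorem 2.9]. It states that $\mathbb R^d$ splits, up to a null set, into two sets on each of which the normalized restriction of $e^{-U/\varepsilon}dq$ satisfies $\operatorname{var}(g)\le C\varepsilon\int|\nabla g|^2$. By the min–max principle, the spectrum of $-L_0$ below some fixed $c>0$ consists of at most two eigenvalues.

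Let $s$ be the norm of $\chi$ minus its mean, so that $s^2\sim Z_*$. Let $e$ and $\tilde e$ be the functions $\chi$ and $\chi_0(U/\varepsilon)\mathbf 1_{\Omega_2}$, centered and divided by $s$. For a suitable $C_0$, the exponentially small number $\eta=\varepsilon^{-C_0}/s$ satisfies
$$
\|e-\tilde e\|\le\eta,\qquad \langle-L_0\tilde e,\tilde e\rangle\le\eta^2 .
$$
Hence $-L_0$ has a normalized second eigenfunction $\varphi$ with $\|\varphi-e\|\le C\eta$.

The next lemma uses the modified norm of Dolbeault, Mouhot and Schmeiser [8].

**Lemma 3.1.** *There is a quadratic form $\mathcal H$ with $\frac14\|f\|^2\le\mathcal H(f)\le\|f\|^2$ such that, for real $f\in D(L)\cap L_0^2$,*
$$
\frac{d}{dt}\mathcal H(P_tf)\le-c\beta\big(\|P_tf\|^2-\langle P_tf,\varphi\rangle^2\big).
$$

*Proof.* Put $u=(1-L_0)^{-1}\Pi f$ and
$$
N=\langle-L_0u,\Pi f\rangle=\varepsilon\|\nabla u\|^2+\|L_0u\|^2,\qquad \mathcal H(f)=\tfrac12\|f\|^2-c_0\beta\langle f,p\cdot\nabla u\rangle .
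$$
Since $\|p\cdot\nabla u\|^2\le N\le\|f\|^2$, the form is equivalent to the norm as claimed when $c_0$ is small.

Let $T=X\Pi$, so that $T^*T=-L_0\Pi$, and let $\gamma'=\gamma+(d-1)\sigma$. We have $(\gamma S+\sigma Q)p=-\gamma'p$ and $X(p\cdot\nabla u)=L_0u+(p\otimes p-\varepsilon I):\nabla^2u$. For $f\in C_c^\infty$, the derivative of $\mathcal H$ in the direction $Lf$ therefore equals
$$
-\mathcal E(f)-c_0\beta N+c_0\beta\big\langle f^\perp,(p\otimes p-\varepsilon I):\nabla^2u+\gamma'p\cdot\nabla u\big\rangle+c_0\beta\big\langle f^\perp,T(1+T^*T)^{-1}T^*f^\perp\big\rangle .
$$
The Gaussian Poincaré inequality gives $\mathcal E(f)\ge\gamma\|f^\perp\|^2$. Bochner's formula and the bound on $\nabla^2U$ give
$$
\|(p\otimes p-\varepsilon I):\nabla^2u\|^2=2\varepsilon^2\|\nabla^2u\|^2\le CN.
$$
The derivative is thus at most
$$
-(\gamma-c_0\beta)\|f^\perp\|^2-c_0\beta N+Cc_0\beta(1+\gamma)\|f^\perp\|N^{1/2}.
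$$
As $\beta(1+\gamma)^2\le4\gamma$, this is at most $-c\beta(\|f^\perp\|^2+N)$ for small $c_0$. The bound extends to $D(L)$ by density. On $L^2_0$, the spectral theorem gives $N\ge c(\|\Pi f\|^2-\langle f,\varphi\rangle^2)$. ∎

### 3.2. Proof of Theorem 2.1

Put $f_0=e$ if $\gamma\le1$, and $f_0=\tilde e+p\cdot\nabla\tilde e/\gamma'$ if $\gamma>1$. Then $Lf_0$ equals $\gamma Se$ or $X(p\cdot\nabla\tilde e)/\gamma'$, respectively. After increasing $C_0$,
$$
\|f_0-e\|\le C\eta,\qquad\|Lf_0\|\le C\beta\eta ,
$$
and $Lf_0$ is supported in $\{H\ge-2\varepsilon\}$. The function $f_0^*(q,p)=f_0(q,-p)$ has the same properties for $L^*$.

Let $t_*=A/\beta$ with a large constant $A$. For $t\le t_*$ it follows that $\|P_te-e\|+\|P_t^*e-e\|\le C_A\eta$. If $f\in L_0^2$ is orthogonal to $e$, then $|\langle P_tf,\varphi\rangle|\le C_A\eta\|f\|$ for these $t$. Lemma 3.1 and Gronwall's inequality give $\|P_{t_*}f\|\le\|f\|/4$. So on $L_0^2$,
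$$
P_{t_*}=e\otimes e+M+O(\eta),
$$
where $M$ acts on the orthogonal complement of $e$ and $\|M\|\le1/4$.

The Riesz projection $\Pi_1$ of $P_{t_*}$ for the circle $|z-1|=1/4$ is therefore real and of rank one. It commutes with $P_t$, and
$$
\|\Pi_1-e\otimes e\|\le C\eta,\qquad \|P_{t_*}(1-\Pi_1)\|\le\tfrac12 .
$$
On its range, $P_t=e^{-\lambda t}$ with $0\le\lambda\le C\beta\eta$. On its kernel, $\|P_t\|\le Ce^{-c\beta t}$. This proves the statement on the spectrum. For the norm of $P_t$, use contractivity when $t\le1/(\varepsilon\beta)$ and this decomposition for larger $t$.

Let $u=\Pi_1e$. Since $|e|\le C/s$ and $\|u-e\|\le C\eta$,
$$
\lambda|\langle u,f_0^*\rangle|=|\langle u,L^*f_0^*\rangle|\le Cs^{-1}\|L^*f_0^*\|_{L^1}+C\eta\|L^*f_0^*\|\le C\beta\eta^2 .
$$
Hence $\lambda\le C\beta\eta^2$, and $s\lambda/r\to0$. Now
$$
h-\chi=-\frac{s\lambda}{r+\lambda}\,u+sg,\qquad g=\big(r(r-L)^{-1}-1\big)(e-u).
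$$
We have $\|g\|\le C\eta$, so $\|h-\chi\|$ is tame. Since $\Pi_1g=0$, we also have $|\langle e,g\rangle|\le C\eta^2$. Therefore
$$
\nu=rs\langle e,\chi-h\rangle=(1+o(1))s^2\lambda+O(rs^2\eta^2).\qquad∎
$$

### 3.3. Test functions and a priori bounds

The equation for $h$ gives $\nu=\mathcal E(h)+r\|h-\chi\|^2$, so $\mathcal E(h)\le\nu$. It also gives $\langle L^*f,h\rangle=r\langle f,h-\chi\rangle$. Since $h-\chi$ has mean zero and tame norm,
$$
\langle L^*f,h\rangle=\mathrm{negl}+\begin{cases}0&\text{if }\|f\|\text{ is tame},\\ -\nu&\text{if }\|f-\chi\|\text{ is tame},\\ \nu&\text{if }\|f-\mathbf 1_{W_1}\|\text{ is tame}.\end{cases} \tag{3.1}
$$
For a function $F(x)$ of the energy,
$$
XF=QF=0,\qquad SF=\frac{|p|^2}{\varepsilon}(F''-F')+dF'. \tag{3.2}
$$
Taking $f=\chi$ in (3.1) shows that $\nu\le\gamma\|S\chi\|_{L^1}+\mathrm{negl}\le C\gamma$.

We next express $\nu$ as a flux. For small $\eta_0>0$, the set $\{U<\eta_0\}$ outside a small fixed ball around $0$ consists of two separated parts, one for each well. Let $Y_0$ be the indicator of the second part, extended into the ball by $\mathbf 1_{q_1>0}$. For $0<a\le1$, let $Y$ be obtained from $Y_0$ by replacing $\mathbf 1_{q_1>0}$ with $\Theta(q_1/(a\sqrt\varepsilon))$. Here $\Theta$ increases smoothly from $0$ to $1$ on $[-1,1]$. Put
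$$
G_\pm=\big\{|q_1|\le a\sqrt\varepsilon,\ \pm p_1\ge2\omega_1a\sqrt\varepsilon,\ |z|\le\sqrt\varepsilon/a\big\},\qquad \pi_\pm=\Phi^{-1}|p\cdot\nabla Y|\,\mu|_{G_\pm}.
$$
We write $o_a(1)$ for a quantity that tends to zero with $a$, uniformly for small $\varepsilon$ in the sense of the upper limit.

Rescale $z$ by $\sqrt\varepsilon$ and use dominated convergence, noting that $U\ge c|q'|^2-Cq_1^2$ near $0$. For bounded $F$ supported in $\{x\le2|\log\varepsilon|^2\}$, this gives
$$
\Phi^{-1}\int F(x)\,(p\cdot\nabla Y)\,h\,d\mu=\pi_+(Fh)-\pi_-(Fh)+o_a(1). \tag{3.3}
$$
As $\varepsilon\to0$ and then $a\to0$, the law of $x$ under $\pi_\pm$ converges to $\varrho\,dx$. Indeed, in the limit $p_1^2/2\varepsilon$ and the $d-1$ transverse oscillator energies, divided by $\varepsilon$, are independent standard exponential variables. Since $|\partial x/\partial p_1|\ge c_a/\sqrt\varepsilon$ on $G_\pm$, we also have
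$$
\pi_\pm\le C_a\mu/\Phi,\qquad \pi_\pm(x\in J)\le C_a|J|\quad\text{for all intervals }J. \tag{3.4}
$$

Let $\gamma\le1$, and apply (3.1) to $f=Y\chi_0(x/|\log\varepsilon|^2-3)$. The term containing $S$ is negligible, because it is supported in $\{x\ge|\log\varepsilon|^2\}$. Hence
$$
\nu/\Phi=\pi_+(h)-\pi_-(h)+o_a(1),\qquad\text{and so}\qquad \nu\le C\min(\gamma,\Phi). \tag{3.5}
$$

**Lemma 3.2.** *For compact $B\subset\Omega_j$ and $c_1>0$,*
$$
\int_{q\in B,\ |p|\ge c_1}|h-(j-1)|^2\,d\mu\le C\,\varepsilon\nu/\gamma+e^{-c/\varepsilon}.
$$

*Proof.* Gaussian integration by parts and the Gaussian Poincaré inequality give
$$
\int|p|^2|h^\perp|^2d\mu\le C\varepsilon^2\int|\nabla_ph|^2d\mu\le C\varepsilon\nu/\gamma .
$$
The function $\Pi h-(j-1)$ depends only on $q$, and its norm on $\{q\in B\}$ is tame by Theorem 2.1. Restricting to $|p|\ge c_1$ gains a factor $e^{-c/\varepsilon}$. ∎

## 4. Local equilibration on energy shells

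We prove Theorem 2.2. The idea is to apply a kinetic Poincaré–Sobolev inequality on tubes around Hamiltonian orbits. The thinnest tubes have width $\sqrt\sigma$, which is the spread caused by the noise in unit time.

Throughout, $(q,n,x)$ ranges over a fixed compact subset of $\Omega_j\times S^{d-1}\times\mathbb R$, on which $v$ is bounded above and below. Integrals without an indicated measure are taken with respect to $dq\,dn\,dx$. Put $\ell=\sqrt\delta$ and
$$
\mathsf e^2=\sigma|\nabla_nh|^2+\delta|\partial_xh|^2+r^2 .
$$
By (2.1) and (3.5),
$$
\int\mathsf e^2\le C\varepsilon^{d-1}. \tag{4.1}
$$

### 4.1. The estimate on a tube

Near a given point $(q,n)$, translate and rotate the coordinates so that $q=0$ and $n=e_1$. Use the variables $t=q_1$, $y=q'$ and $w=n'/n_1$. In them,
$$
X=vn_1(\partial_t+w\cdot\nabla_y+b\cdot\nabla_w),
$$
where $b=b(t,y,w,\varepsilon x)$ is smooth. Formula (2.1) expresses $\gamma S+\sigma Q$ in divergence form in $(w,x)$. Divide the equation $Lh=r(h-\chi)$ by $vn_1$ and move the smooth factors inside the divergence. Since $\gamma\varepsilon\le\sigma$, we get
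$$
(\partial_t+w\cdot\nabla_y+b\cdot\nabla_w)h=\operatorname{div}_wF^w+\partial_xF^x+F_0,
$$
with $|F^w|\le C\sqrt\sigma\,\mathsf e$, $|F^x|\le C\ell\,\mathsf e$ and $|F_0|\le C\mathsf e$.

Let $(y_\alpha,w_\alpha)$ solve $\dot y=w$, $\dot w=b(t,y,w,0)$ with initial value $\alpha$. Fix small constants $\tau_0,\rho_0>0$, and partition $\mathbb R$ into intervals $J$ of length $\ell$. For $\sqrt\sigma\le\rho\le\rho_0$, consider the tube
$$
T=\{|t|<\tau_0,\ |y-y_\alpha(t)|<\rho,\ |w-w_\alpha(t)|<\rho,\ x\in J\}.
$$
Its volume is $|T|\asymp\ell\rho^{2d-2}$. Let $2T$ be the concentric tube with all dimensions doubled.

Substitute $y=y_\alpha+\rho y'$, $w=w_\alpha+\rho w'$ and $x=x_J+\ell\xi/2$, where $x_J$ is the midpoint of $J$. The left side of the equation becomes
$$
(\partial_t+w'\cdot\nabla_{y'})h+\rho^{-1}(b-\dot w_\alpha)\cdot\nabla_{w'}h,
$$
and $\rho^{-1}(b-\dot w_\alpha)$ is bounded on $2T$. The derivatives $\nabla_{w'}h$ and $\partial_\xi h$ and the rescaled terms $F^w/\rho$, $F^x/\ell$ and $F_0$ are all bounded by $C\rho\,\sigma^{-1/2}\mathsf e$. Lemma B.1 therefore gives an exponent $k>2$ such that
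$$
\Big(\frac1{|T|}\int_T|h-h_T|^k\Big)^{1/k}\le C\frac{\rho}{\sqrt\sigma}\,|T|^{-1/2}E_T,\qquad E_T^2=\int_{2T}\mathsf e^2. \tag{4.2}
$$
Here $h_T$ is the mean of $h$ on $T$.

### 4.2. Chaining

Let $E_J^2$ be the integral of $\mathsf e^2$ over the points whose coordinate $x$ is within distance $\ell$ of $J$. By (4.1), $\sum_JE_J^2\le C\varepsilon^{d-1}$.

Choose a connected compact neighborhood $B'$ of $B$ in $\Omega_j$. Since $d\ge2$, the set $B'\times S^{d-1}$ is connected. Cover it by finitely many tubes of fixed width and compare the means on overlapping tubes by (4.2). This gives constants $\bar h_J$ with
$$
\int_{B'\times S^{d-1}\times J}|h-\bar h_J|^2\le C\sigma^{-1}E_J^2. \tag{4.3}
$$
Let $\bar h(x)=\bar h_J$ for $x\in J$. By (N2), the squared $L^2$ norm of $h-\bar h$ on $B'\times S^{d-1}\times I$ is $O(\varepsilon^{d-1}/\sigma)=o(1)$.

Now decrease $\tau_0$ and $\rho_0$ so that tubes meeting $B$ stay over $B'$. In each of finitely many charts, take tubes of width $\sqrt\sigma$ with $\alpha$ in a lattice of mesh $c\sqrt\sigma$. The orbits depend on $\alpha$ in a bi-Lipschitz way. Hence these tubes cover $B\times S^{d-1}\times I$, and their doubles have bounded overlap. Let $\mathfrak m$ satisfy (2.3).

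*Scales above $\sqrt\sigma$.* Compare a tube $T$ of this family with the concentric tubes of widths $\rho_i=2^i\sqrt\sigma\le\rho_0$. By (4.2), consecutive means differ by at most $C\sigma^{-1/2}\rho_i^{2-d}\ell^{-1/2}E_J$. The last mean is compared with $\bar h_J$ by (4.3). Summing over $i$,
$$
|h_T-\bar h_J|\le C\Lambda\,\sigma^{-(d-1)/2}\ell^{-1/2}E_J .
$$
The tubes over $J$ have total $\mathfrak m$-mass at most $C\ell$. The Cauchy–Schwarz inequality gives
$$
\sum_T\mathfrak m(T)|h_T-\bar h_J|\le C\Lambda\,\sigma^{-(d-1)/2}\sum_J\ell^{1/2}E_J\le C\Lambda\,(\varepsilon/\sigma)^{(d-1)/2}. \tag{4.4}
$$

*Scales below $\sqrt\sigma$.* The density of $\mathfrak m$ is at most $C\varepsilon^{1-d}$. Also $\mathfrak m(T)\le A\ell$ and $|T|\asymp\ell\sigma^{d-1}$. Hölder's inequality and (4.2) give
$$
\begin{aligned}
\int_T|h-h_T|\,d\mathfrak m&\le C\varepsilon^{(1-d)/k}\,\mathfrak m(T)^{1-1/k}\,|T|^{1/k-1/2}E_T\\
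&\le C(\varepsilon/\sigma)^{(d-1)(1/2-1/k)}\,\mathfrak m(T)^{1/2}\,\varepsilon^{(1-d)/2}E_T .
\end{aligned}
$$
By the Cauchy–Schwarz inequality and (4.1), the sum over $T$ is at most $C(\varepsilon/\sigma)^{(d-1)(1/2-1/k)}$. Together with (4.4) and (N2), this proves
$$
\int|h-\bar h(x)|\,d\mathfrak m\to0. \tag{4.5}
$$

### 4.3. Proof of Theorem 2.2

Fix a closed ball $B_0\subset\Omega_j$, and let $h^0(x)$ be the mean of $h$ over $B_0\times S^{d-1}$. By (2.1) and Lemma 3.2, for every compact interval $I$,
$$
\int_I\big(|h^0-(j-1)|^2+|(h^0)'|^2\big)e^{-x}dx\le C\nu/\gamma+o(1),
$$
with $C$ independent of $I$. Since $\nu\le C\gamma$, a subsequence of $h^0$ converges locally uniformly to a function $h_j$ satisfying (2.2).

We may assume $B\supset B_0$. Then (4.3) shows that $\bar h-h^0\to0$ in $L^2(I)$, and part 1 follows.

Pass to a subsequence along which $\delta$ converges. If its limit is positive, then $\nu/\gamma\le C\Phi/\gamma\to0$ because $d\ge2$, and $h_j$ is constant by (2.2). Otherwise $\ell\to0$. In either case,
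$$
\text{the oscillation of $h_j$ on intervals of length $O(\ell)$ tends to zero locally uniformly.} \tag{4.6}
$$
The function $\bar h$ is constant on each $J$, converges to $h_j$ in $L^1_{\rm loc}$, and $\mathfrak m(x\in J)\le A|J|$. Hence $\int|\bar h-h_j|\,d\mathfrak m\to0$. With (4.5), this proves part 2. ∎

## 5. Estimate of the capacity

We prove Theorem 2.3. Along a subsequence, one of three cases occurs:

- $\gamma=O(\varepsilon)$, treated in Section 5.2;
- $\varepsilon\ll\gamma\le|\log\varepsilon|^{-3}$, treated in Section 5.3;
- $\gamma\ge|\log\varepsilon|^{-3}$, treated in Section 5.4.

### 5.1. Leaving the saddle

Here $\gamma\le|\log\varepsilon|^{-3}$, condition (N1) holds, and constants may depend on $a$. We treat $G_+$ and the second well. The argument for $G_-$ and the first well is the same.

**Lemma 5.1.** *There are constants $t_0,t_1>0$, a compact set $\mathcal C\subset\Omega_2\times(\mathbb R^d\setminus\{0\})$, a stopping time $\tau\le C|\log\varepsilon|$ and an event $\mathcal G$ with $\inf_{z\in G_+}\mathbb P_z(\mathcal G)\to1$, such that on $\mathcal G$:*

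1. *$z_t\in\mathcal C$ for $\tau\le t\le\tau+t_1$;*
2. *$z_t\notin G_+$ for $t_0\le t\le\tau+t_1$;*
3. *$\int_0^{\tau+t_1}|p_t|^2dt\le C$.*

*Proof.* Put $u=p_1+\omega_1q_1$ and $y=(p_1-\omega_1q_1,\omega_2q_2,\dots,\omega_dq_d,p')$. The linearized Hamiltonian flow is $\dot u=\omega_1u$, $\dot y=Dy$, where $y\cdot Dy\le0$. On $G_+$ we have $u\ge\omega_1a\sqrt\varepsilon$ and $|y|\le A_0u$ for some $A_0\ge1$.

Stop the process when it leaves the region
$$
\omega_1a\sqrt\varepsilon/2\le u\le2r_1,\qquad|y|\le2A_0u,
$$
where $r_1$ is a small constant. With $\iota=\gamma+\sigma$, Itô's formula gives
$$
d\log u=(\omega_1+O(u+\iota))\,dt+dM,\qquad d(y/u)=\big((D-\omega_1)(y/u)+O(u+\iota)\big)dt+dM'.
$$
The martingales $M$ and $M'$ have quadratic variation at most $C\iota t$. Since $\iota|\log\varepsilon|\to0$, Doob's inequality shows that they are $o(1)$ up to time $t_\varepsilon=4|\log\varepsilon|/\omega_1$, on an event $\mathcal G$ whose probability tends to one.

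On $\mathcal G$, for $s\le t$ and $r_1$ small,
$$
\tfrac12\omega_1(t-s)-o(1)\le\log(u_t/u_s)\le2\omega_1(t-s)+o(1),
$$
$$
|y_t|/u_t\le A_0e^{-\omega_1t}+Cr_1+o(1).
$$
The second bound follows from variation of constants and an integration by parts in the martingale term. So the process leaves the region through $u=2r_1$, and does so before $t_\varepsilon$.

Let $\tau$ be the minimum of $t_\varepsilon$ and the hitting time of $u=r_1$, and let $t_1=1/(4\omega_1)$. On $\mathcal G$ we have $\tau\to\infty$. During $[\tau,\tau+t_1]$ the process therefore lies in
$$
\mathcal C=\{r_1/2\le u\le2r_1,\ |y|\le u/4\},
$$
where $U<0$, $q_1>0$ and $p_1>0$. Parts 2 and 3 follow from the exponential growth of $u$. ∎

Define the measure
$$
\mathfrak m(g)=\int\pi_+(dz)\,\mathbb E_z\Big[\mathbf 1_{\mathcal G}\,\frac1{t_1}\int_\tau^{\tau+t_1}g(z_t)\,dt\Big].
$$
We claim that
$$
\mathfrak m\le C\mu/\Phi. \tag{5.1}
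$$
Let $\tau_+$ be the first time in $\{t_0,2t_0,\dots\}$ at which the process is in $G_+$. Decompose the stationary chain $(z_{it_0})$ according to its last visit to $G_+$. This gives Kac's inequality
$$
\int_{G_+}\mathbb E_z\int_0^{\tau_+}g(z_t)\,dt\;\mu(dz)\le t_0\,\mu(g),\qquad g\ge0 .
$$
On $\mathcal G$ we have $\tau_+>\tau+t_1$, so (5.1) follows from (3.4).

Finally, since $|Lh|\le r$, optional stopping gives, uniformly on $G_+$,
$$
h(z)=\mathbb E_z\,\frac1{t_1}\int_\tau^{\tau+t_1}h(z_t)\,dt+o(1). \tag{5.2}
$$

### 5.2. The turnover regime

Let $\gamma=O(\varepsilon)$, so that $K(\gamma)\to1$. Take $h_1,h_2$ from Theorem 2.2.

**Step 1: values in the neck.** The energy satisfies
$$
dx=\gamma(d-|p|^2/\varepsilon)\,dt+\sqrt{2\delta}\;p\cdot dB .
$$
By part 3 of Lemma 5.1 and Doob's inequality, we may add to $\mathcal G$ the condition
$$
\sup_{t\le\tau+t_1}|x_t-x_0|\le A_1\sqrt\delta .
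$$
For large $A_1$, this costs probability at most $C/A_1^2$. By (3.4) and (5.1), the corresponding measure $\mathfrak m$ satisfies (2.3). Now (5.2), part 2 of Theorem 2.2 and (4.6) give
$$
\limsup\pi_+(|h-h_2(x)|)\le C/A_1^2 .
$$
Letting $A_1\to\infty$ and arguing in the same way for $G_-$, we obtain
$$
\pi_+(|h-h_2(x)|)\to0,\qquad\pi_-(|h-h_1(x)|)\to0. \tag{5.3}
$$

If $\theta\to\infty$, then $\nu/\gamma\to0$ by (3.5), so $h_1=0$ and $h_2=1$ by (2.2). Then (3.5) and (5.3) give $\nu/\Phi\to1$, as required.

From now on we assume that $\theta\to\theta_*<\infty$ and $\nu/\gamma\to\alpha$.

**Step 2: below the barrier.** Let $Y_1=1-Y$ and $Y_2=Y$. Suppose that $F$ is smooth, vanishes for large $x$, and has compactly supported derivative. By (3.2), part 1 of Theorem 2.2 and bounded convergence,
$$
\int Y_j\,(SF)\,h\,d\mu\to dV_j\int(e^{-x}F')'\,h_j\,dx. \tag{5.4}
$$
Here we used $\int_{\Omega_j\times S^{d-1}}(-2U)^{d/2}\,dq\,dn=dV_j$. The same limit holds with $\mathbf 1_{\Omega_j}$ in place of $Y_j$.

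Apply (3.1) to $f=F(x)\mathbf 1_{W_j}$, where $F$ is supported in $(-\infty,0)$ and equals $1$ near $-\infty$. Dividing by $\gamma$ gives
$$
\alpha=-dV_j\int e^{-x}F'g_j'\,dx .
$$
The function $F'$ is an arbitrary test function on $(-\infty,0)$ with integral $-1$. Hence $e^{-x}g_j'=\alpha/(dV_j)$ on $(-\infty,0)$. By (2.2), the constant of integration vanishes. Thus $\psi=h_2-h_1=1-g_1-g_2$ satisfies
$$
\psi(x)=1-(\alpha/V_*)\,e^x\qquad(x\le0). \tag{5.5}
$$

**Step 3: exchange through the neck.** Apply (3.1) to $f=F(x)Y_j$ with $F\in C_c^\infty(\mathbb R)$. This gives
$$
\int F\,(p\cdot\nabla Y_j)\,h\,d\mu=\gamma\int Y_j\,(SF)\,h\,d\mu+\mathrm{negl}.
$$
Divide by $\Phi$ and use (3.3), (5.3) and (5.4). Letting $\varepsilon\to0$ and then $a\to0$, we find
$$
\theta_*\frac{dV_j}{V_*}\,(e^{-x}h_j')'=(-1)^j\varrho\,\psi
$$
in the sense of distributions. Since $V_*/(dV_1)+V_*/(dV_2)=1$, it follows that
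$$
\theta_*(e^{-x}\psi')'=\varrho\,\psi .
$$

If $\theta_*>0$, then Lemma A.1 and (5.5) give
$$
R_d(\theta_*)=-\theta_*\psi'(0)=\theta_*\alpha/V_*=\lim\nu/\Phi .
$$
If $\theta_*=0$, then $\psi=0$ on $(0,\infty)$. Continuity at $0$ and (5.5) give $\alpha=V_*$. Hence $\nu\sim\gamma V_*=\Phi\theta\sim\Phi R_d(\theta)$.

### 5.3. Intermediate friction

Let $\gamma\le|\log\varepsilon|^{-3}$. This subsection and the next do not use (N2). By (5.1), (5.2) and Lemma 3.2,
$$
\pi_+(1-h)+\pi_-(h)\le C_a\Big(\frac{\varepsilon\nu}{\gamma\Phi}\Big)^{1/2}+o(1).
$$
With (3.5), this gives
$$
\Big|\frac\nu\Phi-1\Big|\le C_a\Big(\frac{\varepsilon\nu}{\gamma\Phi}\Big)^{1/2}+o_a(1). \tag{5.6}
$$
If $\gamma\gg\varepsilon$, then $\nu/\Phi\to1$. In this case $K(\gamma)R_d(\theta)\to1$ as well.

### 5.4. Strong friction

Let $\gamma\ge|\log\varepsilon|^{-3}$. Then $\sigma/\gamma\to0$ and $R_d(\theta)\to1$. We use Kramers' solution of the linearized equation [14] as a test function, as is done at fixed friction in [3, 16].

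Write $K=K(\gamma)$, so that $K^2+\gamma K/\omega_1=1$. Put
$$
b=K/\omega_1,\qquad \varsigma^2=\gamma K\varepsilon/\omega_1^3\asymp\varepsilon\min(\gamma,1).
$$
Let $G$ and $G'$ be the distribution function and the density of $\mathcal N(0,\varsigma^2)$, evaluated at $q_1-bp_1$. Direct computation gives
$$
(-X+\gamma S)G=O(b|q|^2)\,G',\qquad \varsigma^2+b^2\varepsilon=\varepsilon/\omega_1^2 .
$$
Let $\phi_V$ be the centered Gaussian density of variance $V$, and put $V'=\varepsilon/\omega_1^2-\varsigma^2/2$. Gaussian convolution gives
$$
\Pi G'=\phi_{\varepsilon/\omega_1^2}(q_1),\qquad \Pi(G'^2)=\frac{\phi_{V'}(q_1)}{2\sqrt\pi\,\varsigma},\qquad \Pi\big((G-\mathbf 1_{q_1>0})^2\big)\le e^{-q_1^2/2V'}. \tag{5.7}
$$
For the last bound, use that if two Gaussian variables both exceed a threshold, then so does their average. Note also that
$$
e^{-q_1^2/2V'}\,e^{\omega_1^2q_1^2/2\varepsilon}\le e^{-c\varsigma^2q_1^2/\varepsilon^2}.
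$$

Let $\rho=\varepsilon^{2/5}$. On $\{|q|\le2\rho\}$, replacing $U$ by its quadratic part changes $\mu$ by a factor $1+o(1)$. Let $\zeta(q)$ be a cutoff at scale $\rho$, equal to $1$ for $|q|\le\rho$ and to $0$ for $|q|\ge2\rho$. For small $c_0$, the function $\hat Y=Y_0\,\chi_0(U/(c_0\rho^2)-3)$ is smooth on $\{|q|\ge\rho\}$. Take
$$
f=\zeta G+(1-\zeta)\hat Y,\qquad \mathbf A=(G-\hat Y)\nabla\zeta+(1-\zeta)\nabla\hat Y .
$$
By (5.7), $\|f-\chi\|$ is tame. Moreover $\|\mathbf A\|$ and $\|G'\nabla\zeta\|$ are $O(\varepsilon^N)$ for every $N$.

We have $L^*f=\zeta L^*G-p\cdot\mathbf A$. Formula (3.1) and Gaussian integration by parts give
$$
\nu=-\langle\zeta L^*G,h\rangle+\varepsilon\int\mathbf A\cdot\nabla_ph\,d\mu-\varepsilon b\int\partial_1\zeta\,G'h\,d\mu+\mathrm{negl}.
$$
We estimate the three terms.

*First term.* By the first identity in (5.7), the part coming from $-X+\gamma S$ is $O(b\Phi\rho^3/\varepsilon)=o(K\Phi)$. By the second identity,
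$$
\sigma\int\zeta^2|\nabla_nG|^2d\mu=\sigma b^2\int\zeta^2|p'|^2G'^2d\mu\le C\frac\sigma\gamma K\Phi .
$$
Since $\mathcal E(h)\le\nu$, the part coming from $\sigma Q$ is $o(K\Phi+\nu)$.

*Second term.* It is bounded by $\|\mathbf A\|(\varepsilon\nu/\gamma)^{1/2}$, which is $o(K\Phi+\nu)$.

*Third term.* On the support of $\nabla\zeta$, the norm of $h-\mathbf 1_{q_1>0}$ is tame. We may therefore replace $h$ by $\mathbf 1_{q_1>0}$, with an error $o(K\Phi)$. The first identity in (5.7) then gives the value $(1+o(1))\,b\omega_1\Phi$.

Since $b\omega_1=K$, we conclude that $\nu\sim K\Phi$. This completes the proof of Theorem 2.3. ∎

### 5.5. Proof of Proposition 2.6

By Theorem 2.1, it suffices to estimate $\nu/\Phi$. The general upper bound is (3.5). For $\gamma\ge|\log\varepsilon|^{-3}$, the lower bound follows from Section 5.4. For smaller $\gamma$, fix $a$ so small that the last term of (5.6) is at most $1/2$. Then (5.6) forces $\nu/\Phi\ge c\min(1,\gamma/\varepsilon)$.

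In the separable case, normalize $U_1(0)=U_2(0)=0$ and take
$$
f=\chi_0\big((p_1^2/2+U_1(q_1))/\varepsilon\big)\,\mathbf 1_{q_1>0}.
$$
Then $Xf=0$ and $\|f-\chi\|\le C$. By (3.1), $\nu\le\mathcal E(f)^{1/2}\nu^{1/2}+\mathrm{negl}$. Finally,
$$
\mathcal E(f)=\int\chi_0'^2\,\frac{p_1^2}{\varepsilon^2}\big(\gamma\varepsilon+\sigma|p'|^2\big)\mathbf 1_{q_1>0}\,d\mu\le C\,\frac{\gamma+\sigma}{\varepsilon}\,\Phi .\qquad∎
$$

## Appendix A. Properties of the turnover function

**Lemma A.1.** *The function $R_d$ is continuous. For every $b>0$, with $c_b=\int_0^b\varrho\,dx$,*
$$
\big(e^b/\theta+1/c_b\big)^{-1}\le R_d(\theta)\le\min(1,\theta).
$$
*In particular, $R_d(\theta)\sim\theta$ as $\theta\to0$ and $R_d(\theta)\to1$ as $\theta\to\infty$. If $\psi$ is admissible in the definition of $R_d$ and solves $\theta(e^{-x}\psi')'=\varrho\psi$, then $R_d(\theta)=-\theta\psi'(0)$.*

*Proof.* As an infimum of affine functions, $R_d$ is concave and hence continuous. The upper bounds come from $\psi=1$ and $\psi=(1-e^x)_+$.

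The Cauchy–Schwarz inequality gives $(1-\psi(x))^2\le e^x\int\psi'^2e^{-y}dy$. So the functional is at least the average of $\theta e^{-b}(1-\psi)^2+c_b\psi^2$ against $\varrho/c_b$ on $(0,b)$. Minimizing pointwise gives the lower bound.

By a cutoff argument, the equation can be tested with every bounded element of $H^1(e^{-x}dx)$. A solution is therefore a minimizer, and testing with $1-\psi$ gives $R_d(\theta)=\int\varrho\psi\,dx$. The function $e^{-x}\psi'$ has a limit at $+\infty$, which must be zero because $\psi$ is bounded. Integrating the equation over $(0,\infty)$ finishes the proof. ∎

For $d=2$, the solution on $(0,\infty)$ is a multiple of $e^{x/2}\operatorname{Ai}\big(\theta^{-1/3}(x+\theta/4)\big)$. Matching at $0$ gives
$$
R_2(\theta)=\frac{\theta\,\mathsf a}{1+\mathsf a},\qquad \mathsf a=-\frac12-\theta^{-1/3}\,\frac{\operatorname{Ai}'(\theta^{2/3}/4)}{\operatorname{Ai}(\theta^{2/3}/4)} .
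$$

## Appendix B. A kinetic Poincaré–Sobolev inequality

Inequalities of the following kind are known; see [1, 7, 22]. We include a proof of the version used above. For $t,\xi\in\mathbb R$ and $y,w\in\mathbb R^{d-1}$, let
$$
\mathcal Q_s=\{|t|<s\tau_0,\ |y|<s,\ |w|<s,\ |\xi|<s\}.
$$

**Lemma B.1.** *There are $k>2$ and $C$ with the following property. If $u$ is smooth and $(\partial_t+w\cdot\nabla_y)u=\operatorname{div}_{w,\xi}F+F_0$ on $\mathcal Q_2$, then*
$$
\|u-u_{\mathcal Q_1}\|_{L^k(\mathcal Q_1)}\le C\mathcal D,\qquad \mathcal D=\big\||\nabla_{w,\xi}u|+|F|+|F_0|\big\|_{L^2(\mathcal Q_2)} .
$$

*Proof.* Let $\bar u(t,y)$ be the mean of $u$ in $(w,\xi)$. Then $\|u-\bar u\|_{L^2}\le C\mathcal D$. Integrate the equation against a test function $\phi(w,\xi)$. This gives
$$
\Big\|\Big(\int\phi\Big)\partial_t\bar u+\Big(\int w\phi\Big)\cdot\nabla_y\bar u\Big\|_{H^{-1}}\le C_\phi\mathcal D .
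$$
The moments of $\phi$ can be prescribed freely, so $\|\nabla\bar u\|_{H^{-1}}\le C\mathcal D$. Nečas' inequality [20] states that $\|g-\operatorname{mean}g\|_{L^2}\le C\|\nabla g\|_{H^{-1}}$ on a bounded Lipschitz domain. Hence $\|u-c\|_{L^2(\mathcal Q_2)}\le C\mathcal D$ for some constant $c$.

The fields $\partial_{w_i}$, $\partial_\xi$ and $X_0=\partial_t+w\cdot\nabla_y$ satisfy the bracket condition. Let $\|g\|_*=\|g\|_{L^2}+\|\nabla_{w,\xi}g\|_{L^2}$, with dual norm $\|\cdot\|_*'$. Hörmander's inequality [13, Section 3] gives $\kappa>0$ such that
$$
\|g\|_{H^\kappa}\le C\big(\|g\|_*+\|X_0g\|_*'\big)
$$
for all smooth $g$ supported in a fixed compact set. Apply this to $u-c$ times a cutoff equal to $1$ on $\mathcal Q_1$, and use the Sobolev embedding. ∎

## References

1. D. Albritton, S. Armstrong, J.-C. Mourrat and M. Novack. Variational methods for the kinetic Fokker–Planck equation. *Anal. PDE* 17 (2024).
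2. A. Bianchi and A. Gaudillière. Metastable states, quasi-stationary distributions and soft measures. *Stochastic Process. Appl.* 126 (2016).
3. J.-F. Bony, D. Le Peutrec and L. Michel. Eyring–Kramers law for Fokker–Planck type differential operators. arXiv:2201.01660.
4. M. Borkovec and B. J. Berne. Reaction dynamics in the low pressure regime: the Kramers model and collisional models of molecules with many degrees of freedom. *J. Chem. Phys.* 82 (1985).
5. A. Bovier, V. Gayrard and M. Klein. Metastability in reversible diffusion processes II. *J. Eur. Math. Soc.* 7 (2005).
6. M. Büttiker, E. P. Harris and R. Landauer. Thermal activation in extremely underdamped Josephson-junction circuits. *Phys. Rev. B* 28 (1983).
7. Y. Cao, J. Lu and L. Wang. On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics. *Arch. Ration. Mech. Anal.* 247 (2023).
8. J. Dolbeault, C. Mouhot and C. Schmeiser. Hypocoercivity for linear kinetic equations conserving mass. *Trans. Amer. Math. Soc.* 367 (2015).
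9. P. Hänggi, P. Talkner and M. Borkovec. Reaction-rate theory: fifty years after Kramers. *Rev. Mod. Phys.* 62 (1990).
10. B. Helffer, M. Klein and F. Nier. Quantitative analysis of metastability in reversible diffusion processes via a Witten complex approach. *Mat. Contemp.* 26 (2004).
11. B. Helffer and F. Nier. *Hypoelliptic Estimates and Spectral Theory for Fokker–Planck Operators and Witten Laplacians.* Lecture Notes in Math. 1862, Springer, 2005.
12. F. Hérau, M. Hitrik and J. Sjöstrand. Tunnel effect for Kramers–Fokker–Planck type operators. *Ann. Henri Poincaré* 9 (2008).
13. L. Hörmander. Hypoelliptic second order differential equations. *Acta Math.* 119 (1967).
14. H. A. Kramers. Brownian motion in a field of force and the diffusion model of chemical reactions. *Physica* 7 (1940).
15. C. Landim, D. Marcondes and I. Seo. A resolvent approach to metastability. *J. Eur. Math. Soc.* 27 (2025).
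16. S. Lee, M. Ramil and I. Seo. Eyring–Kramers law for the underdamped Langevin process. arXiv:2503.12610.
17. R. A. Marcus. Unimolecular dissociations and free radical recombination reactions. *J. Chem. Phys.* 20 (1952).
18. V. I. Mel'nikov and S. V. Meshkov. Theory of activated rate processes: exact solution of the Kramers problem. *J. Chem. Phys.* 85 (1986).
19. G. Menz and A. Schlichting. Poincaré and logarithmic Sobolev inequalities by decomposition of the energy landscape. *Ann. Probab.* 42 (2014).
20. J. Nečas. Sur les normes équivalentes dans $W^{(k)}_p(\Omega)$ et sur la coercivité des formes formellement positives. In *Équations aux dérivées partielles*, Presses Univ. Montréal, 1966.
21. S. Olla, S. R. S. Varadhan and H.-T. Yau. Hydrodynamical limit for a Hamiltonian system with weak noise. *Comm. Math. Phys.* 155 (1993).
22. A. Pascucci and S. Polidoro. The Moser's iterative method for a class of ultraparabolic equations. *Commun. Contemp. Math.* 6 (2004).
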